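\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,bm,microtype}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\An}{\mathbb A}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\Mah}{\mathsf M}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rank}
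\numberwithin{equation}{section}

\title[Projections of self-similar sets with two independent rotations]
{Positive length of all projections of self-similar sets with two independent rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E$ be a planar self-similar set with two rotation angles that are independent in a polynomial sense, with an arbitrary exponent. We prove that if $\dim_HE>1$, then the projections of $E$ have uniformly positive length, and each has fibres of dimension $\dim_HE-1$ over almost every point of its image. No separation is assumed. Jin and Sahlsten obtained these conclusions for $\dim_HE>1+2\tau$ under a simultaneous Diophantine condition with exponent $\tau$. Our theorem gives the sharp threshold $\dim_HE>1$ for every $\tau<1$, and it applies whenever two of the rotations are algebraic and multiplicatively independent. One Diophantine rotation is not enough. The proof constructs in each direction a convolution measure on $E$ whose rotations avoid all resonant directions. These directions are counted using heights and a reverse Minkowski inequality.
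\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}

By Marstrand's theorem \cite{Mar54}, a planar Borel set of dimension greater than one projects onto a set of positive length in almost every direction. For a self-similar set with dense rotations one would like to replace \emph{almost every} by \emph{every}. Peres and Shmerkin \cite{PS09} did this for the dimension of the projections, and Shmerkin and Solomyak \cite{SS16} showed that the directions with zero length form a set of dimension zero. In $\R^d$, $d\ge3$, Jin and Sahlsten \cite{JS26a} proved that dense rotations do give positive volume for every projection. Algom, Rodriguez Hertz and Wang \cite{ARW26} obtained the analogous result for nonlinear conformal systems in the plane.

Planar similarities are different, because arithmetic resonances can make some projections singular \cite{Ra17}. Rapaport \cite{Ra20} ruled this out for homogeneous strongly separated systems whose parameter lies outside a non-explicit set of dimension zero. An explicit criterion was found recently by Jin and Sahlsten \cite{JS26b}. Write $\|t\|$ for the distance from $t$ to $\Z$. A vector of angles $\bm\alpha=(\alpha_1,\ldots,\alpha_m)$ satisfies $(D)_\tau$ if $\max_j\|q\alpha_j\|\ge cq^{-\tau}$ for some $c>0$ and all integers $q\ge1$. By \cite[Theorem 1.1]{JS26b}, every projection of the attractor $E$ has positive length if $(D)_\tau$ holds and $\dim_HE>1+2\tau$. This forces $\tau<1/2$, and it requires more than $2/(\dim_HE-1)$ rationally independent angles.

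The aim of this paper is to remove the loss $2\tau$. We show that two independent angles suffice in the whole range $\dim_HE>1$.

\subsection{Self-similar sets with two independent rotations}

Identify $\R^2$ with $\CC$, let $\LL$ be Lebesgue measure on $\R$, and put $\pi_\theta z=\re(e^{-2\pi\ii\theta}z)$ for $\theta\in\T=\R/\Z$. Throughout, $E$ is the attractor of an iterated function system (IFS)
$$
 S_i(z)=\lambda_iz+t_i,\qquad \lambda_i=r_ie^{2\pi\ii\alpha_i},\quad 0<r_i<1,\quad t_i\in\CC,\quad 1\le i\le m.
$$
We say that $\bm\alpha$ satisfies the \emph{polynomial independence condition} (PI) if there is $\sigma>0$ such that, for every integer $M\ge2$, some pair of indices $i,j$ satisfies
\begin{equation}\label{eq:PI}
 \|a\alpha_i+b\alpha_j\|\ge M^{-\sigma}
 \qquad\text{for all }a,b\in\Z\text{ with }0<\max\{|a|,|b|\}\le M.
\end{equation}
The exponent $\sigma$ is arbitrary, and the pair may depend on $M$.

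\begin{theorem}\label{thm:sets}
Suppose that $\bm\alpha$ satisfies \textup{(PI)} and $\dim_HE>1$. Then
$$
 \inf_{\theta\in\T}\LL(\pi_\theta E)>0,
$$
and for every $\theta\in\T$,
$$
 \dim_H\bigl(E\cap\pi_\theta^{-1}\{y\}\bigr)=\dim_HE-1
 \quad\text{for }\LL\text{-almost every }y\in\pi_\theta E.
$$
\end{theorem}

\begin{corollary}\label{cor:cases}
Suppose that $\dim_HE>1$. The conclusions of Theorem \ref{thm:sets} hold in each of the following cases.
\begin{enumerate}
\item[(i)] $\bm\alpha$ satisfies $(D)_\tau$ for some $\tau<1$.
\item[(ii)] For some $i,j$, the numbers $1,\alpha_i,\alpha_j$ are algebraic and linearly independent over $\Q$.
\item[(iii)] For some $i,j$, the numbers $e^{2\pi\ii\alpha_i},e^{2\pi\ii\alpha_j}$ are algebraic and multiplicatively independent.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(1)] Case (i) contains \cite[Theorem 1.1]{JS26b}. It covers almost every $\bm\alpha$ as soon as $m\ge2$, for all contraction ratios and translations at once. Case (iii) covers, for instance, every IFS in which the rotations $(3+4\ii)/5$ and $(5+12\ii)/13$ occur.
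\item[(2)] The threshold is sharp. Condition (PI) implies dense rotations, and then all projections are null if $\dim_HE\le1$, by a theorem of Farkas \cite{Far16}. So under (PI), if one projection has positive length, then all do.
\item[(3)] Two angles cannot be reduced to one. Proposition \ref{prop:example} gives sets of dimension arbitrarily close to $2$, with a single Diophantine rotation, that have null projections. In particular, (i) is false for unrestricted $\tau$.
\item[(4)] Shmerkin and Usuki \cite{SU26} prove the upper bound $\dim_HE-1$ for \emph{all} fibres, under the open set condition and a different polynomial condition on the angles.
\end{itemize}
\end{remark}

\subsection{Results on measures}

Theorem \ref{thm:sets} comes from the construction of measures adapted to the direction.

\begin{theorem}\label{thm:measures}
Suppose that $\bm\alpha$ satisfies \textup{(PI)} and $1<s<\dim_HE$. There is $C<\infty$ such that, for every $\theta\in\T$, there is a probability measure $\eta$ on $E$ with $\eta(B(z,\rho))\le C\rho^s$ for all $z,\rho$, whose projection $(\pi_\theta)_*\eta$ has a density of $L^2$ norm at most $C$.
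\end{theorem}

The measure $\eta$ depends on $\theta$ and is not self-similar. We do not improve the theorems of \cite{JS26b} on self-similar measures or on sumsets. We also leave open whether (PI) can be weakened to linear independence of $1,\alpha_i,\alpha_j$ over $\Q$ for some $i,j$.

\subsection*{Structure of the paper}

Section \ref{sec:strategy} describes the argument. Section \ref{sec:L2} constructs convolution measures on $E$ and bounds the growth of their projected $L^2$ norms. Section \ref{sec:count} counts resonant directions. Section \ref{sec:ac} proves Theorems \ref{thm:measures} and \ref{thm:sets}. Appendix \ref{sec:ex} contains the proof of Corollary \ref{cor:cases} and the example with one rotation.

\section{Proof strategy}\label{sec:strategy}

\subsection{Increments and resonances}

The method of \cite{JS26b} uses that the direction seen by a cylinder of generation $n$ is equidistributed at scale $n^{-1/(2\tau)}$. The $n$th scale then contributes about $n^{-(s-1)/(2\tau)}$, which is summable when $s>1+2\tau$. We use the arithmetic structure of the available directions as well as their distribution.

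We work with infinite convolutions $\sum_n a_1\cdots a_nd_n$, whose linear parts $a_n$ we are free to choose. Such measures were used for non-homogeneous systems in \cite{SSS18}. Following an idea of Shmerkin \cite{Sh14}, we reserve two small parts of each digit $d_n$ to produce Fourier decay. The contribution of the $n$th scale is then $O(n^{-5/4})$, unless the current direction is \emph{resonant}. Roughly, this means that the corresponding line contains a point $x$, $|x|\asymp1$, with
$$
 \sum_{p\le(\log n)^C}\|\re(x\lambda^{-p})\|^2\le A\log n,
$$
where $\lambda$ is the current linear part and $A$ is a large constant. Cheng, Fang, Ma and Zhang \cite{CFMZ26} also combine reserved decay with a superlogarithmic count of rounding errors, in their work on rational Bernoulli convolutions. In their setting the Subspace Theorem excludes resonances. Here resonances exist and must be avoided.

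\subsection{Avoiding resonant directions}

We keep $a_n$ constant on long stretches and occasionally insert an extra rotation at random. By (PI), the direction at time $n$ is then spread over a two-dimensional geometric progression with $n^{1+c}$ well separated points. This is where two angles are needed. We show that only $n^{c'}$ of these points are resonant, with $c'<c$. A union bound gives a sequence $(a_n)$ that avoids resonances at all large times.

\subsection{Counting resonant directions}

The Erd\H os--Kahane argument (see \cite{PSS00}) gives this count only for small $A$. Proposition \ref{prop:key} gives it for every $A$, and is the main step.

If $\lambda$ is algebraic, many resonant points differ by nearly algebraic numbers of small height. Such numbers have large product sets, whereas a geometric progression does not. For general $\lambda$, a large family of resonant points gives many short vectors in a lattice. A reverse Minkowski inequality then forces $1/\lambda$ to be extremely close to an algebraic number of bounded Mahler measure. This is a counting relative of Pisot's theorem \cite{Pi38}, and of the algebraic approximations in \cite{BV19}. Finally, a height bound of Amoroso and David \cite{AD99} shows that this cannot happen for all available linear parts at once, if they are transcendental.

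\section{$L^2$ bounds for convolution measures}\label{sec:L2}

We now construct the measures and reduce their $L^2$ norms to sums of rounding errors. Until the end of Section \ref{sec:ac} we assume (PI) and fix $1<s<\dim_HE$. Constants $c,C>0$ may change from line to line and never depend on the direction.

\subsection{Subsystems and digits}

The following lemma adapts the homogeneous approximation of \cite{PS09}.

\begin{lemma}\label{lem:sub}
There are $s_0>1$, $\lambda_*\in\CC\setminus\{0\}$ and finite sets $\Delta_0,\ldots,\Delta_3\subset\CC$ with $|\Delta_1|=|\Delta_2|=2$ such that the following holds for
$$
 \mathcal B=\{\lambda_*\lambda_i^e:1\le i\le m,\ e=0,1,2\},\qquad
 \mathcal A=\mathcal B\cup\{\lambda\lambda_j:\lambda\in\mathcal B,\ 1\le j\le m\}.
$$
\begin{enumerate}
\item[(i)] For each $a\in\mathcal A$, the number $a/|a|$ is not a root of unity, $|a|\le1/3$, $|\Delta_0|\ge|a|^{-s_0}$ and $|\Delta_3|\ge|a|^{-(s-1)}$.
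\item[(ii)] Let $a_1,a_2,\ldots\in\mathcal A$ and $\Lambda_n=a_1\cdots a_n$, with $\Lambda_0=1$. The sums
\begin{equation}\label{eq:series}
 \sum_{n\ge0}\Lambda_n(d_{0,n}+d_{1,n}+d_{2,n}+d_{3,n}),\qquad d_{i,n}\in\Delta_i,
\end{equation}
lie in one translate of $E$. Two sums whose digits first differ at index $n$ are at distance at least $c|\Lambda_n|$.
\end{enumerate}
\end{lemma}

\begin{proof}
After scaling, each $S_i$ maps the closed unit disc $\mathbb D$ into itself. For a word $w$, write $S_w$ for the corresponding composition. Choose $s<s'<s''<\dim_HE$. For small $\rho$, the set $E$ contains at least $\rho^{-s''}$ points at mutual distance at least $5\rho$. Each lies in a disc $S_w(\mathbb D)$ of radius between $\rho\min_ir_i$ and $\rho$. These discs are disjoint, and the words have only $O(\log^m(1/\rho))$ different linear parts. So there is a set $\mathcal W(\rho)$ of at least $\rho^{-s'}$ such words with a common linear part.

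Fix a two-element subset $\mathcal U$ of some $\mathcal W(\rho_0)$. Choose $s_0>1$ and $\vartheta\in(0,1)$ with $\vartheta s'>s_0$ and $(1-\vartheta)s'>s-1$. The words
$$
 uu'ww',\qquad u,u'\in\mathcal U,\quad w\in\mathcal W(\rho^{\vartheta}),\quad w'\in\mathcal W(\rho^{1-\vartheta}),
$$
give disjoint discs and have a common linear part $\mu$ with $|\mu|\asymp\rho$. Their translation parts are sums of four terms depending on $u,u',w,w'$ respectively. Let $\Delta_1,\Delta_2,\Delta_0,\Delta_3$ be the sets of these terms.

By (PI), some $\alpha_l$ is irrational. Put $\lambda_*=\mu\lambda_l^t$. Each of the at most $3m(m+1)$ products defining $\mathcal A$ has rational angle for at most one $t$, so some $0\le t\le3m(m+1)$ makes all the angles irrational. Since $|a|\asymp\rho$ on $\mathcal A$, (i) holds for small $\rho$. For each $a\in\mathcal A$ fix a word $v_a$ with linear part $a/\mu$. The infinite words $(u_0u_0'w_0w_0'v_{a_1})(u_1u_1'w_1w_1'v_{a_2})\cdots$ code the points \eqref{eq:series}, up to a translation depending only on $(a_n)$. Disjointness of the discs gives the separation in (ii).
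\end{proof}

From now on the digits $d_{i,n}$ are independent and uniformly distributed. By the lemma, the laws of $\sum\Lambda_nd_{0,n}$, of $\sum\Lambda_nd_{3,n}$ and of \eqref{eq:series} give a disc of radius $\rho$ mass at most
\begin{equation}\label{eq:frost}
 C\rho^{s_0},\qquad C\rho^{s-1},\qquad C\rho^{s},
\end{equation}
respectively. The same holds for the sums over $n<\ell$ when $\rho\ge|\Lambda_\ell|$.

\subsection{Growth of the $L^2$ norm}

For a measure $\eta$ on $\CC$, write $\widehat\eta(\xi)=\int e^{-2\pi\ii\re(\xi z)}\dd\eta(z)$. The Fourier transform of $(\pi_\theta)_*\eta$ is then $t\mapsto\widehat\eta(t\omega)$, where $\omega=e^{-2\pi\ii\theta}$.

Let $\ba=a_1\cdots a_\ell$ be a word in $\mathcal A$, and let $|\omega|=1$. Put $R_\ba=|\Lambda_\ell|^{-1}$, $\omega_\ba=\omega\Lambda_\ell/|\Lambda_\ell|$ and $b_+=\max_{a\in\mathcal A}|a|^{-1}$. For $i=0,1,2$, let $\eta_{i,\ba}$ be the law of $\sum_{n<\ell}\Lambda_n(d_{0,n}+\cdots+d_{i,n})$, and define
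\begin{gather*}
 \Phi_i(\ba,\xi)=|\widehat\eta_{i,\ba}(\xi)|^2,\qquad
 G_i(\ba,\omega)=\int_{|t|\le R_\ba}\Phi_i(\ba,t\omega)\dd t,\\
 J_i(\ba,\omega)=\sum_{q\in\Z}\sup\bigl\{\Phi_i(\ba,t\omega):t\in[q,q+1],\ R_\ba\le|t|\le b_+R_\ba\bigr\},
\end{gather*}
with $\sup\varnothing=0$. The rounding errors are measured by
$$
 W(\ba,x)=\sum_{p=1}^\ell\|\re x_p\|^2,\qquad x_p=\frac{x}{a_\ell a_{\ell-1}\cdots a_{\ell-p+1}}.
$$
For $i=1,2$, let $\delta_i$ be the difference of the two points of $\Delta_i$, and put $X_i(\omega)=\{t\delta_i\omega:t\in\R,\ 1\le|t|\le b_+\}$.

\begin{lemma}\label{lem:growth}
For all words $\ba,\bb$ and all $a\in\mathcal A$,
\begin{align}
 G_i(\ba\bb,\omega)&\le CG_i(\ba,\omega)G_i(\bb,\omega_\ba),\label{eq:sub}\\
 G_i(\ba\bb a,\omega)&\le G_i(\ba\bb,\omega)+2G_i(\ba,\omega)J_i(\bb,\omega_\ba),\label{eq:incr}\\
 J_i(\bb,\omega)&\le CG_{i-1}(\bb,\omega)\sup_{x\in X_i(\omega_\bb)}e^{-W(\bb,x)}\qquad(i=1,2).\label{eq:kill}
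\end{align}
\end{lemma}

\begin{proof}
Let $\nu,\mu$ be finite measures on $\R$ with $|\nu|\le\mu$, and let $I$ be an interval of length $R$ and centre $t_0$. The function $\chi(t)=(1-|t|/R)_+$ has nonnegative Fourier transform, so
\begin{equation}\label{eq:major}
 \int_I|\widehat\nu|^2\le2\int\chi(t-t_0)|\widehat\nu(t)|^2\dd t\le2\int\chi|\widehat\mu|^2\le2\int_{-R}^R|\widehat\mu|^2.
\end{equation}
On a unit interval we have $\sup|f|^2\le2\int(|f|^2+|f'|^2)$. All our measures are supported in a fixed disc, so \eqref{eq:major} also applies to the derivative of the Fourier transform. Hence
\begin{equation}\label{eq:cells}
 \sum_{|q|\le b_+R_\bb+1}\ \sup_{t\in[q,q+1]}\Phi_i(\bb,t\omega)\le CG_i(\bb,\omega).
\end{equation}
Now $\Phi_i(\ba\bb a,t\omega)\le\Phi_i(\ba\bb,t\omega)=\Phi_i(\ba,t\omega)\Phi_i(\bb,t\omega_\ba/R_\ba)$. On each interval $[qR_\ba,(q+1)R_\ba]$, we bound the second factor by its supremum, and the integral of the first by $2G_i(\ba,\omega)$ using \eqref{eq:major}. This gives \eqref{eq:incr}, and with \eqref{eq:cells} it gives \eqref{eq:sub}.

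For $R_\bb\le|t|\le b_+R_\bb$, the point $x=t\delta_i\omega_\bb/R_\bb$ lies in $X_i(\omega_\bb)$, and
$\Phi_i(\bb,t\omega)=\Phi_{i-1}(\bb,t\omega)\prod_p\cos^2(\pi\re x_p)$.
Since $\cos^2(\pi y)\le e^{-\|y\|^2}$, \eqref{eq:kill} follows from \eqref{eq:cells}.
\end{proof}

Given a sequence $(a_n)$ and $\omega$, write $\omega_n=\omega_{a_1\cdots a_n}$ and $J_i(n,\ell)=J_i(a_{n-\ell+1}\cdots a_n,\omega_{n-\ell})$. By \eqref{eq:incr}, the quantity $\max_{n'\le n}G_i(a_1\cdots a_{n'},\omega)$ grows by a factor at most $1+2J_i(n,\ell)$ from $n$ to $n+1$. So for any $n_0\ge1$ and any $1\le\ell_n\le n$,
\begin{equation}\label{eq:iterate}
 G_i(a_1\cdots a_N,\omega)\le2b_+^{n_0}\exp\Bigl(2\sum_{n_0\le n<N}J_i(n,\ell_n)\Bigr).
\end{equation}

The next lemma is a form of the correlation dimension theorem of Nazarov, Peres and Shmerkin \cite{NPS12}. Here $a^{(n)}$ denotes the constant word of length $n$.

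\begin{lemma}\label{lem:NPS}
For every $\varepsilon>0$, we have $G_0(a^{(n)},\omega)\le C_\varepsilon e^{\varepsilon n}$ for all $a\in\mathcal A$, $n$ and $\omega$.
\end{lemma}

\begin{proof}
Fix $\ell\ge1$, and let $\eta=\eta_{0,a^{(\ell)}}$ and $R=|a|^{-\ell}$. By the bound on unit intervals, polar coordinates and \eqref{eq:frost}, the mean of $J_0(a^{(\ell)},\cdot)$ over the circle is at most
$$
 \frac CR\int_{|\xi|\le2b_+R}\bigl(|\widehat\eta|^2+|\nabla\widehat\eta|^2\bigr)\dd\xi
 \le CR\iint e^{-\pi R^2|z-z'|^2}\dd\eta(z)\dd\eta(z')\le CR^{1-s_0}.
$$
Choose $\ell$ so that this is below $\varepsilon/3$. The function $J_0(a^{(\ell)},\cdot)$ is continuous, so its averages along the irrational rotation by $a/|a|$ converge uniformly to its mean. Now apply \eqref{eq:iterate} with $n_0=\ell_n=\ell$.
\end{proof}

\section{Counting resonant directions}\label{sec:count}

By \eqref{eq:kill}, an increment is small unless $W$ is small somewhere on the current line. We now bound the number of such lines in a geometric progression. The line through $x\ne0$ is recorded by the unit complex number $x/\bar x$.

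Fix an integer $C_0\ge2\sigma$ such that the annulus $\An=\{C_0^{-1}\le|x|\le C_0\}$ contains all the sets $X_i(\omega)$ and $X_i(\omega)/\lambda_j$. A \emph{$k$-progression} is a set
$$
 Z=\{\zeta_0\zeta_1^a\zeta_2^b:0\le a,b<6^{k-2}\}
$$
of $36^{k-2}$ points of the unit circle at mutual distance at least $e^{-C_0k}$. Points of $\An$ with different values $x/\bar x\in Z$ are at distance at least $ce^{-C_0k}$.

\begin{proposition}\label{prop:key}
For every $A>0$ there is an integer $C_A\ge2$ with the following property. For all large $k$, there are $\lambda\in\mathcal B$ and intervals of integers $I_1,I_2\subset[1,k^{C_A}]$, with $\max I_1<\min I_2$, such that
$$
 \Bigl|Z\cap\Bigl\{x/\bar x:x\in\An,\ \sum_{n\in I}\|\re(x\lambda^{-n})\|^2\le Ak\Bigr\}\Bigr|\le2^k
$$
for $I\in\{I_1,I_2\}$ and every $k$-progression $Z$.
\end{proposition}

We prove this for algebraic $\lambda_*$ in Subsection \ref{sec:alg}, and for transcendental $\lambda_*$ in Subsections \ref{sec:lattice}--\ref{sec:trans}. In both cases we write $\beta=1/\lambda$, which is non-real with $|\beta|\ge3$, and
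$$
 \re(x\beta^n)=K_n(x)+\epsilon_n(x),\qquad K_n(x)\in\Z,\quad|\epsilon_n(x)|\le1/2.
$$
Ties are rounded towards zero, so that $\epsilon_n(-x)=-\epsilon_n(x)$.

We write $\hgt$ for the absolute logarithmic height and $\Mah$ for the Mahler measure, and use their standard properties \cite[Chapter 1]{BG06}. These include Northcott's finiteness theorem and Liouville's inequality $|\xi|\ge e^{-\deg\xi\cdot\hgt\xi}$ for $\xi\ne0$. For a polynomial $F$, the norms of its coefficient vector satisfy $\Mah(F)\le|F|_2$ and $|F|_1\le2^{\deg F}\Mah(F)$.

\subsection{The Erd\H os--Kahane bound}

We first record a counting lemma, and deduce the classical case of small $A$, which we also need.

\begin{lemma}\label{lem:predict}
Let $f_j:\Z^{j-1}\to\R$, $1\le j\le n$, be functions and let $V>0$. The number of $y\in\Z^n$ with $\sum_j(y_j-f_j(y_1,\ldots,y_{j-1}))^2\le V$ is at most $\exp(CV\log(2+n/V))$.
\end{lemma}

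\begin{proof}
Let $e_j$ be $y_j$ minus the nearest integer to $f_j(y_1,\ldots,y_{j-1})$. Then $e$ determines $y$, and $|e_j|\le2|y_j-f_j|$, so $\sum|e_j|\le4V$. For $0<q\le1/2$, there are at most $q^{-4V}(\sum_{e\in\Z}q^{|e|})^n\le q^{-4V}e^{4qn}$ such vectors. Take $q=1/(2+n/V)$.
\end{proof}

\begin{lemma}\label{lem:EK}
There is $\gamma>0$ such that, for all large $k$, every word $\bb$ of length $2C_0k$ and every $k$-progression $Z$,
$$
 \bigl|Z\cap\{x/\bar x:x\in\An,\ W(\bb,x)\le\gamma k\}\bigr|\le2^k.
$$
\end{lemma}

\begin{proof}
The letters are non-real, so $x_p$ is a real-linear function of $\re x_p$ and $\re x_{p+1}$ with bounded coefficients, and hence so is $\re x_{p+2}$. Let $y_p$ be the nearest integer to $\re x_p$. There are boundedly many choices for $y_1,y_2$. By Lemma \ref{lem:predict} with $V=C\gamma k$, there are at most $2^k$ sequences $(y_p)$ if $\gamma$ is small. The last two terms determine $x$ up to an error $O(3^{-2C_0k})$, and so determine $x/\bar x\in Z$.
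\end{proof}

\subsection{Algebraic linear parts}\label{sec:alg}

The following product estimate is due to Bourgain, Konyagin and Shparlinski \cite{BKS08} over $\Q$; see \cite{BGKS12} for number fields. We include the argument.

\begin{lemma}\label{lem:product}
Fix integers $d,T$. If $U$ is a set of nonzero elements of height at most $H$ in a number field of degree at most $d$, then its $T$-fold product set has at least $e^{-o(H)}|U|^T$ elements as $H\to\infty$, uniformly in the field.
\end{lemma}

\begin{proof}
By induction it suffices to show $|UV|\ge e^{-o(H)}|U||V|$ for two such sets. Uniformly in the field, there are $H^{O(1)}$ units of height at most $2H$, there are $O(Y^2)$ ideals of norm at most $Y$, and an ideal of norm $e^{O(H)}$ has $e^{o(H)}$ divisors. By the first fact we may replace each element $u$ by its fractional ideal $\mathfrak a_u/\mathfrak b_u$, where $\mathfrak a_u,\mathfrak b_u$ are coprime and have norm at most $e^{dH}$.

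Fix $\delta>0$. If an ideal of norm at least $e^{\delta H}$ divides at least $e^{-\delta^2H}|U|$ of the numerators in $U$, keep only these elements and cancel the ideal. Do the same for denominators, and repeat. This never increases $|UV|$. It stops after at most $2d/\delta$ steps, having reduced $|U|$ by a factor at most $e^{2d\delta H}$. By the divisor bound, for each $v\in V$, at least half of the remaining $u$ have both $\gcd(\mathfrak a_u,\mathfrak b_v)$ and $\gcd(\mathfrak b_u,\mathfrak a_v)$ of norm below $e^{\delta H}$. These two ideals and $uv$ determine $\mathfrak a_u\mathfrak a_v$ and $\mathfrak b_u\mathfrak b_v$. So each product arises from at most $e^{4\delta H+o(H)}$ such pairs. Since $\delta$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} when $\lambda_*$ is algebraic]
Take $\lambda=\lambda_*$, and let $P=\sum P_iz^i\in\Z[z]$ be the minimal polynomial of $\beta$, of degree $d$. Let $R$ be a large integer, specified in Step 3. The constants $C$ below do not depend on $R$. Choose $\delta>0$ small in terms of $R$. Let $I=[R^{t_0}k,R^{t_1}k)$, where $1\le t_0<t_1$ are fixed and $\sum_{t_0\le t<t_1}\delta/t>A$. The harmonic series diverges, so there are two disjoint intervals of this form.

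Let $X\subset\An$ be a set of points with distinct values $x/\bar x\in Z$ and $\sum_{n\in I}\epsilon_n(x)^2\le Ak$. We must show that $|X|\le2^k$.

\emph{Step 1: a common pattern.} For each $x\in X$ there is $t\in[t_0,t_1)$ such that, with $h=R^tk$, we have $\sum_{h\le n<Rh}\epsilon_n(x)^2\le\delta k/t$. The integers
\begin{equation}\label{eq:pattern}
 \sum_iP_iK_{n+i}(x)=-\sum_iP_i\epsilon_{n+i}(x),\qquad h\le n<Rh-d,
\end{equation}
have sum of squares at most $C\delta k/t$. By Lemma \ref{lem:predict}, the number of such sequences is at most
$$
 \exp\bigl(C(\delta k/t)\log(2+tR^{t+1}/\delta)\bigr)\le e^{k/10}
$$
for all $t\ge1$, by the choice of $\delta$. So there is $X'\subset X$, with $|X|\le t_1e^{k/10}|X'|$, on which $t$ and the sequence \eqref{eq:pattern} are constant.

\emph{Step 2: differences are nearly algebraic.} Fix $x_0\in X'$. Let $Q=P/(z-\beta)$, so that $Q(\beta)\ne0=Q(\bar\beta)$. For $x\in X'$, put
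$$
 V_n=\sum_iQ_i\bigl(K_{n+i}(x)-K_{n+i}(x_0)\bigr)=\tfrac12(x-x_0)\beta^nQ(\beta)+O(1).
$$
By Step 1, $V_{n+1}=\beta V_n$ for $h\le n<Rh-d$. Taking $n=Rh-d$ above, we see that the number $z(x)=2V_h/(\beta^hQ(\beta))\in\Q(\beta)$ satisfies
\begin{equation}\label{eq:nearalg}
 |x-x_0-z(x)|\le C3^{-Rh},\qquad\hgt z(x)\le Ch.
\end{equation}

\emph{Step 3: replacing $x_0$ by an algebraic number.} To each relation
\begin{equation}\label{eq:relation}
 \prod_{l=1}^8x_l/\bar x_l=\prod_{l=1}^8x_l'/\bar x_l',\qquad x_l,x'_l\in X',
\end{equation}
attach the polynomial
$\Psi(w)=\im\prod_l(w+z(x_l))\overline{(w+z(x'_l))}$
in $\re w$ and $\im w$. The relation says that $\prod_lx_l\bar x_l'$ is real, so $|\Psi(x_0)|\le C3^{-Rh}$ by \eqref{eq:nearalg}. Choose among these polynomials a basis of their real span, and let $\Sigma$ be the sum of the squares of its members. The basis has bounded size. So $\Sigma$ has degree at most $32$, its coefficients lie in $\Q(\beta,\bar\beta,\ii)$ and have height at most $Ch$, and $\Sigma(x_0)\le C3^{-2Rh}$.

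Let $w$ be the lexicographically first minimiser of $\Sigma$ on a closed dyadic square of side $2^{-3C_0k}$ containing $x_0$. Each coordinate of $w$ is a function of the coefficients and the square. By the Tarski--Seidenberg theorem, its graph is described by sign conditions on a fixed finite list of integer polynomials. For given parameters the coordinate is unique, so it is a root of a polynomial in the list that does not vanish identically for those parameters. Hence $\re w$ and $\im w$ are algebraic, of bounded degree and of height at most $Ch$. The same then holds for $\Sigma(w)$. Since $0\le\Sigma(w)\le C3^{-2Rh}$, Liouville's inequality gives $\Sigma(w)=0$ once $R$ is large enough. We fix such an $R\ge3C_0$. Then every $\Psi$ vanishes at $w$.

\emph{Step 4: counting.} Put $u(x)=(w+z(x))/\overline{(w+z(x))}$ for $x\in X'$. These numbers lie in a field of bounded degree and have height at most $Ch=O(k)$. They are distinct, because $|u(x)-x/\bar x|\le C2^{-3C_0k}$. By Step 3, \eqref{eq:relation} implies $\prod u(x_l)=\prod u(x_l')$. So the $u(x)$ have no more $8$-fold products than $Z$ has, namely at most $(8\cdot6^k)^2$. Lemma \ref{lem:product} gives $|X'|\le6^{k/4}e^{o(k)}$. Since $6^{1/4}e^{1/10}<2$, we get $|X|\le2^k$ for large $k$.
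\end{proof}

\subsection{A reverse Minkowski inequality}\label{sec:lattice}

For a Euclidean lattice $L$, let $\det L$ be its covolume in its span. The lattice is \emph{stable} if $\det L=1$ and every sublattice has determinant at least $1$. We use two known results.
\begin{itemize}
\item[(a)] A stable lattice of rank $n$ has covering radius at most $C\sqrt n$, with $C$ absolute. Regev and Stephens-Davidowitz \cite[Section 6]{RS24} proved this with $C$ a multiple of the slicing constant, and Klartag and Lehec \cite{KL25} proved that the slicing constant is bounded.
\item[(b)] If $B\subset\Z^n$ is finite and $|B+B|\le K|B|$ with $K\ge2$, then an affine subspace of dimension at most $C\log K$ contains at least $K^{-C}|B|$ points of $B$, with $C$ absolute. This is the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite[Theorem 1.3]{GGMT25}.
\end{itemize}
We need the following consequence, in which no logarithmic loss is allowed. See \cite{LRR26} for recent work on reverse Minkowski inequalities.

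\begin{lemma}\label{lem:RM}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for large $D$. If $L$ has rank at most $D$ and all its sublattices have determinant at least $1$, then $L$ has at most $e^{\varepsilon D}$ vectors of norm at most $\sqrt{\delta D}$.
\end{lemma}

\begin{proof}
Let $n=\rk L$. The successive quotients in the canonical filtration of $L$ (see \cite{Gr84} or \cite[Section 2]{RS24}) are dilates of stable lattices, by factors at least $1$. Undoing these dilations on the corresponding orthogonal subspaces is a contraction that maps $L$ onto a stable lattice. The Voronoi cells of the latter have volume one, so (a) gives
\begin{equation}\label{eq:RM}
 |L\cap B(0,\rho)|\le\operatorname{vol}B(0,\rho+C\sqrt n)\le\bigl(C(1+\rho/\sqrt n)\bigr)^n.
\end{equation}
The same applies to every sublattice of $L$.

Fix a large integer $T$ and let $B_j=L\cap B(0,2^{-j}\sqrt D)$. Since $|B_0|\le e^{CD}$, some $1\le j\le T$ has $|B_j+B_j|\le|B_{j-1}|\le e^{CD/T}|B_j|$. By (b), a sublattice of rank at most $CD/T$ has at least $e^{-CD/T}|B_j|$ vectors of norm at most $\sqrt D$. Applying \eqref{eq:RM} to it gives $|B_T|\le|B_j|\le\exp(CDT^{-1}\log T)$. Take $\delta=4^{-T}$.
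\end{proof}

\subsection{Resonances and algebraic approximation}

Put $\kappa=30\log b_+$. We call $\beta$ \emph{$D$-approximable} if there is an algebraic number $\xi$ with
$$
 \deg\xi\le D,\qquad\Mah(\xi)\le e^\kappa,\qquad|\beta-\xi|\le e^{-D^{10}}.
$$

\begin{lemma}\label{lem:cover}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for large integers $D$. If $1/\beta\in\mathcal B$ and $\beta$ is not $D$-approximable, then there is an integer $h\in[3D/4,D^{12}-10D]$ such that
$$
 X^*=\Bigl\{x\in\CC:|x|\le2C_0,\ \sum_{h\le n<h+10D}\epsilon_n(x)^2\le\delta D\Bigr\}
$$
is a union of at most $e^{\varepsilon D}$ sets of diameter at most $|\beta|^{-D}$.
\end{lemma}

\begin{proof}
The idea is to find a polynomial $P$ that takes the place of the minimal polynomial in \eqref{eq:pattern}.

\emph{Step 1: the polynomial.} Let $\mathcal P_n$ be the lattice $\Z[z]_{<n}$ of polynomials of degree less than $n$, with the quadratic form
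$$
 q_n(F)=|F|_2^2+|\beta^{D-n}F(\beta)|^2.
$$
For a sublattice $\NN$, put $\psi(\NN)=\log\det\NN-\kappa\rk\NN$. We use the usual Harder--Narasimhan argument \cite{Gr84}, which rests on the inequality
\begin{equation}\label{eq:submod}
 \psi(\NN+\NN')+\psi(\NN\cap\NN')\le\psi(\NN)+\psi(\NN').
\end{equation}
By \eqref{eq:submod}, there is a largest minimiser $\NN_n\subset\mathcal P_n$ of $\psi$, and it is primitive. Call $\NN$ \emph{tame} if $\psi(\NN)\le\psi(\NN')$ for all $\NN'\subset\NN$. Equivalently, every quotient lattice of $\NN$ of rank $j$ has determinant at most $e^{\kappa j}$. The lattice $\NN_n$ is tame, and by \eqref{eq:submod} it contains every tame sublattice of $\mathcal P_n$. Tameness is preserved by injective maps that do not increase norms. The inclusion and multiplication by $z$ are such maps from $\mathcal P_n$ to $\mathcal P_{n+1}$, so
$$
 \NN_n+z\NN_n\subset\NN_{n+1}.
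$$

We have $\det\NN_n\ge1$, and $\det\mathcal P_n\le|\beta|^{3D}$ because $q_n$ differs from the standard form by a form of rank at most two and trace at most $|\beta|^{2D}$. So $\psi(\NN_n)\le\psi(\mathcal P_n)$ gives $n-\rk\NN_n\le D/10$. For $n>D/10$, the lattice $\NN_n$ is therefore nonzero, and its rank increases by at least one at each step. It cannot increase by two or more at every step up to $D/4$. So we may fix $n\le D/4$ with $r=\rk\NN_n\ge1$ and $\rk\NN_{n+1}=r+1$.

If $V\subset\Q[z]$ has dimension $r$ and $\dim(V+zV)=r+1$, then $V=P\,\Q[z]_{<r}$ for some $P$. Indeed, for $r\ge2$ the space $V'=\{F\in V:zF\in V\}$ has dimension $r-1$ and $V'+zV'=V$, so this follows by induction. By Gauss's lemma, $\NN_n=P\,\Z[z]_{<r}$ for some $P\in\Z[z]$ with $\deg P+r\le D/4$. Applying tameness to the quotient by $P\,\Z[z]_{<r-1}$, we find a monic $Q_*\in\R[z]$ of degree $r-1$ with
\begin{equation}\label{eq:Qstar}
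 q_n(PQ_*)\le e^{2\kappa}.
\end{equation}
In particular $\Mah(P)\le e^\kappa$ and $|P|_1\le2^De^\kappa$.

\emph{Step 2: the choice of $h$.} Let $h$ be the least integer in $[D-n,D^{12}-10D]$ with $|\beta^hP(\beta)|\ge|\beta|^{-2D}$. It exists, since otherwise $|P(\beta)|\le3^{10D-D^{12}}$, and the root of $P$ nearest to $\beta$ would make $\beta$ $D$-approximable. We claim that
\begin{equation}\label{eq:form}
 |F|_2^2+|\beta^hF(\beta)|^2\le2q_n(F)\qquad\text{for }F=PQ,\ Q\in\R[z]_{<r}.
\end{equation}
This is clear if $h=D-n$. Otherwise it follows from $|\beta^hP(\beta)|\le|\beta|^{1-2D}$ and
$|Q(\beta)|\le|2\beta|^r\Mah(Q)\le|\beta|^{D/2}|F|_2$.

\emph{Step 3: counting patterns.} For $x\in X^*$ and $0\le j<8D$, put $y_j=\sum_iP_iK_{h+j+i}(x)$. Let $\bm\epsilon=(\epsilon_{h+i}(x))_{0\le i<10D}$. For $Q\in\R[z]_{<8D}$ we have
\begin{equation}\label{eq:pairing}
 \sum_jQ_jy_j=\re\bigl(x\beta^hP(\beta)Q(\beta)\bigr)-\langle PQ,\bm\epsilon\rangle.
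\end{equation}
By \eqref{eq:form}, $(y_0,\ldots,y_{r-1})$ defines a vector of the dual lattice $\NN_n^*$ of squared norm at most $2(|x|^2+\delta D)\le3\delta D$. By tameness, all sublattices of $e^\kappa\NN_n^*$ have determinant at least $1$. So for small $\delta$, Lemma \ref{lem:RM} leaves at most $e^{\varepsilon D/3}$ choices for this vector. Taking $Q=zQ_*$ in \eqref{eq:pairing} then leaves $O(\sqrt D)$ choices for $y_r$.

For the remaining entries, let $N=(z-\beta)(z-\bar\beta)$. Let $g_0,g_1,\ldots$ be the Gram--Schmidt orthogonalisation of $PN,zPN,z^2PN,\ldots$ for the standard inner product, without normalisation. Thus $g_l$ is the shortest polynomial $PNQ$ with $Q$ monic of degree $l$. By \eqref{eq:Qstar}, $|g_l|_2\le|PNQ_*|_2\le C$ for $l\ge r-1$. The polynomial $g_l/P$ is monic of degree $l+2$ and vanishes at $\beta$. By \eqref{eq:pairing}, $y_{l+2}$ differs from a fixed linear function of $y_0,\ldots,y_{l+1}$ by $-\langle g_l,\bm\epsilon\rangle$. Bessel's inequality gives
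$$
 \sum_{r-1\le l<8D-2}\langle g_l,\bm\epsilon\rangle^2\le C\delta D.
$$
So for small $\delta$, Lemma \ref{lem:predict} leaves at most $e^{\varepsilon D/3}$ choices for $y_{r+1},\ldots,y_{8D-1}$.

There are thus at most $e^{\varepsilon D}$ sequences $(y_j)$. If $x,x'$ give the same sequence, then $|\re((x-x')\beta^{h+j}P(\beta))|\le|P|_1$ for $j=8D-2$ and $j=8D-1$. As $\beta$ is non-real, $|x-x'|\le C2^D|\beta|^{-6D}\le|\beta|^{-D}$.
\end{proof}

The bound $e^{\varepsilon D}$ is much larger than the bound $2^k$ that we need. We close the gap by adding many rescaled resonant points.

\begin{lemma}\label{lem:amplify}
There is $\delta>0$ such that the following holds for large $k$ and integers $D\ge k^2$. Suppose that $1/\beta\in\mathcal B$ and $\beta$ is not $D$-approximable. Then every $k$-progression contains at most $e^{k/2}$ points $x/\bar x$ with $x\in\An$ and $\sum_{D/2\le n\le D^{12}}\epsilon_n(x)^2\le\delta k$.
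\end{lemma}

\begin{proof}
Take $\delta$, $h$ and $X^*$ from Lemma \ref{lem:cover} with $\varepsilon=1/(64C_0)$. Choose one $x$ for each point to be counted, and let $X$ consist of these and their negatives. Then $X$ is $ce^{-C_0k}$-separated. Put $g=2C_0k$ and $t=\lfloor D/(4g)\rfloor$. Let $x_0,\ldots,x_{t-1}$ be independent and uniform in $X$, and let $x=\sum_{l<t}\beta^{-lg}x_l$. Then $|x|\le2C_0$ and $|\epsilon_n(x)|\le|\sum_l\epsilon_{n-lg}(x_l)|$. The summands are independent with mean zero, and $h-lg\ge D/2$, so
$$
 \mathbb E\sum_{h\le n<h+10D}\epsilon_n(x)^2\le t\delta k\le\delta D/2.
$$
Hence $x\in X^*$ for at least half of the tuples. Considering the first index where two tuples differ, we see that their sums are at distance at least $ce^{-C_0k}|\beta|^{-D/4}>|\beta|^{-D}$. Therefore $|X|^t\le2e^{\varepsilon D}$. Since $t\ge D/(16C_0k)$, this gives $|X|\le2e^{k/4}$.
\end{proof}

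\subsection{Transcendental linear parts}\label{sec:trans}

It remains to find a linear part that is not approximable. We use two height bounds. By Dobrowolski \cite{Do79}, a nonzero algebraic number of degree $d$ that is not a root of unity has height at least $cd^{-2}$. By Amoroso and David \cite{AD99}, multiplicatively independent algebraic numbers $\xi,\xi'$ satisfy
\begin{equation}\label{eq:AD}
 \hgt\xi\cdot\hgt\xi'\ge c\,d^{-1}(\log3d)^{-C},\qquad d=[\Q(\xi,\xi'):\Q].
\end{equation}

\begin{lemma}\label{lem:AD}
If $\lambda_*$ is transcendental, then for every large $D$ there is $\lambda\in\mathcal B$ such that $1/\lambda$ is not $D$-approximable.
\end{lemma}

\begin{proof}
Suppose not, and let $\xi_0,\xi_{i,1},\xi_{i,2}$ approximate the inverses of $\lambda_*,\lambda_*\lambda_i,\lambda_*\lambda_i^2$. The number $\xi_0\xi_{i,2}-\xi_{i,1}^2$ has degree at most $D^3$, bounded height, and modulus $O(e^{-D^{10}})$. By Liouville's inequality it vanishes.

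Let $i,j$ be the pair given by (PI) for $M=D^{13}$. We claim that $\xi_0$ is multiplicatively independent of $\xi_{i,1}$ or of $\xi_{j,1}$. Otherwise $\rho_i=\xi_0/\xi_{i,1}$ and $\rho_j=\xi_0/\xi_{j,1}$ generate a group of rank one in a field of degree at most $D^3$. Its torsion subgroup has order at most $2D^6$, and a generator modulo torsion has height at least $cD^{-6}$. Since $\rho_i,\rho_j$ have bounded height, $\rho_i^a\rho_j^b=1$ for some $0<\max\{|a|,|b|\}\le CD^{12}$. But $\rho_i,\rho_j$ are within $O(e^{-D^{10}})$ of $\lambda_i,\lambda_j$, so this contradicts \eqref{eq:PI}.

So we have $\xi_0\xi_2=\xi_1^2$ with $\xi_0,\xi_1$ multiplicatively independent, where we have dropped the index $i$ or $j$. Let $F=\Q(\xi_0,\xi_1)$ have degree $d$. An embedding of $F$ that fixes $\xi_1$ is determined by the image of $\xi_0$, and also by the image of $\xi_2$. One of these two images has modulus at least $|\xi_1|\ge2$. Each of $\xi_0,\xi_2$ has at most $\kappa/\log2$ such conjugates. Hence $[F:\Q(\xi_1)]\le C$ and $\hgt\xi_1\le C/d$. Also $d\le2\deg\xi_0\deg\xi_2$, so one of $\xi_0,\xi_2$ has height at most $Cd^{-1/2}$. Either of them is multiplicatively independent of $\xi_1$ and generates $F$ together with it. Now \eqref{eq:AD} shows that $d$ is bounded. By Northcott's theorem, $\xi_0$ lies in a finite set independent of $D$. For large $D$ this contradicts $0<|\lambda_*^{-1}-\xi_0|\le e^{-D^{10}}$.
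\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} when $\lambda_*$ is transcendental]
Take $\delta$ from Lemma \ref{lem:amplify} and an integer $T>A/\delta$. Let $D_t=k^{2\cdot13^t}$ for $0\le t<2T|\mathcal B|$. The ranges $[D_t/2,D_t^{12}]$ are disjoint. By Lemma \ref{lem:AD}, there are $\lambda\in\mathcal B$ and $2T$ values of $t$ for which $1/\lambda$ is not $D_t$-approximable. Let $I_1$ be the smallest interval containing the first $T$ of the corresponding ranges, and $I_2$ the smallest containing the last $T$. If $\sum_{n\in I}\epsilon_n(x)^2\le Ak$, then the sum over one of the $T$ ranges in $I$ is at most $\delta k$. By Lemma \ref{lem:amplify}, the count is at most $Te^{k/2}\le2^k$.
\end{proof}

\section{Absolute continuity and dimension conservation}\label{sec:ac}

We now choose the linear parts so as to avoid the directions counted in Lemma \ref{lem:EK} and Proposition \ref{prop:key}. The lemma controls $G_1$ on words of polylogarithmic length. The proposition then makes the increments of $G_2$ summable.

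\subsection{Proof of the measure theorem}

\begin{proof}[Proof of Theorem \ref{thm:measures}]
Put $A=2C_0\log b_++\log32$ and $L_k=k^{C_A}$. Let $k_0$ be large, independent of $\theta$. For $k\ge k_0$, let $\lambda^{(k)}\in\mathcal B$ be given by Proposition \ref{prop:key}.

\emph{Step 1: a random sequence.} Put $a_n=\lambda_*$ for $n\le16^{k_0}$. For $k\ge k_0$, consider the block of times $\mathcal E_k=(16^k,16^{k+1}]$. Mark the times $16^k+2^kq$, $1\le q\le m6^k$, and divide them into $m$ groups of $6^k$. Let $N_{k,j}$, $k\ge k_0$, $1\le j\le m$, be independent and uniform in $\{0,\ldots,6^k-1\}$. Put $a_n=\lambda^{(k)}\lambda_j$ at the first $N_{k,j}$ times of the $j$th group, and $a_n=\lambda^{(k)}$ at all other times in $\mathcal E_k$.

Fix $\omega=e^{-2\pi\ii\theta}$ and write $\ba(n,\ell)=a_{n-\ell+1}\cdots a_n$. For $k\ge k_0+2$, call $n\in\mathcal E_k$ \emph{bad} if one of the following holds:
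\begin{enumerate}
\item[(B1)] $W(\ba(n,2C_0k),x)\le\gamma k$ for some $x\in X_1(\omega_n)$;
\item[(B2)] $n\ge16^k+L_k$, and $W(\ba(n,L_k),x)\le Ak$ for some $x\in X_2(\omega_n)$.
\end{enumerate}

\emph{Step 2: bad times can be avoided.} Let $i,j$ be the pair given by (PI) for $M=6^k$; necessarily $i\ne j$. Condition on all the variables except $N_{k-2,i}$ and $N_{k-2,j}$. The words in (B1) and (B2) are then fixed, and $\omega_n^2$ is uniformly distributed on a $k$-progression. On $X_1(\omega_n)$ and on $X_2(\omega_n)$, the value of $x/\bar x$ is a fixed multiple of $\omega_n^2$. By Lemma \ref{lem:EK}, (B1) holds for at most $2^k$ values of $\omega_n^2$.

In the word in (B2), all letters but at most one equal $\lambda=\lambda^{(k)}$. So either $x_p=x\lambda^{-p}$ for all $p\in I_1$, or there is a fixed $l$ with $x_p=(x/\lambda_l)\lambda^{-p}$ for all $p\in I_2$. By Proposition \ref{prop:key}, (B2) also holds for at most $2^k$ values of $\omega_n^2$. The probability that some time is bad is therefore at most
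$$
 \sum_{k\ge k_0+2}16^{k+1}\cdot2^{k+1}\cdot36^{2-k}<1.
$$
We fix a sequence $(a_n)$ with no bad time.

\emph{Step 3: the increments.} Let $n\in\mathcal E_k$ with $k\ge k_0+2$. The word $\ba(n,2C_0k)$ is a concatenation of at most three constant words. By \eqref{eq:sub} and Lemma \ref{lem:NPS}, its value of $G_0$ is at most $Ce^{\gamma k/2}$ in every direction. Since (B1) fails, \eqref{eq:kill} gives
\begin{equation}\label{eq:level1}
 J_2(n,2C_0k)\le J_1(n,2C_0k)\le Ce^{-\gamma k/2}.
\end{equation}
Suppose also that $n\ge16^k+L_k$. We apply \eqref{eq:iterate} to the word $\ba(n,L_k)$, with $n_0$ and all the lengths equal to $2C_0k$. By \eqref{eq:level1},
$$
 G_1\bigl(\ba(n,L_k),\omega_{n-L_k}\bigr)\le2b_+^{2C_0k}\exp\bigl(CL_ke^{-\gamma k/2}\bigr)\le Cb_+^{2C_0k}.
$$
Since (B2) fails, \eqref{eq:kill} and the choice of $A$ give
\begin{equation}\label{eq:level2}
 J_2(n,L_k)\le C32^{-k}.
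\end{equation}
Now apply \eqref{eq:iterate} to the whole sequence with $n_0=16^{k_0+2}+1$. We use \eqref{eq:level2} where it is available, and \eqref{eq:level1} at the remaining times, of which there are at most $L_k$ in $\mathcal E_k$. For every $N$ this gives
$$
 G_2(a_1\cdots a_N,\omega)\le C\exp\Bigl(C\sum_k\bigl(L_ke^{-\gamma k/2}+16^{k+1}32^{-k}\bigr)\Bigr)\le C.
$$

\emph{Step 4: the measure.} Let $\eta'$ be the law of $\sum_n\Lambda_n(d_{0,n}+d_{1,n}+d_{2,n})$, and $\eta''$ the law of $\sum_n\Lambda_nd_{3,n}$. We have $|\widehat{\eta'}|^2\le\Phi_2(a_1\cdots a_N,\cdot)$ for every $N$. By Plancherel's theorem, $(\pi_\theta)_*\eta'$ has a density $f$ with $\|f\|_2\le C$. So $(\pi_\theta)_*(\eta'*\eta'')$ has the density
\begin{equation}\label{eq:density}
 g(y)=\int f(y-\pi_\theta z)\dd\eta''(z),\qquad\|g\|_2\le C.
\end{equation}
By Lemma \ref{lem:sub} and \eqref{eq:frost}, a translate $\eta$ of $\eta'*\eta''$ has the required properties.
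\end{proof}

\subsection{Proof of the set theorem}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Keep the notation above, and let $E',E''$ be the supports of $\eta',\eta''$. Take $f$ to be Borel and to vanish outside $\pi_\theta E'$. By Cauchy--Schwarz, $\LL\{g>0\}\ge\|g\|_2^{-2}\ge c$. If $g(y)>0$, then by \eqref{eq:density} the set
$$
 B_y=\{z''\in E'':y-\pi_\theta z''\in\pi_\theta E'\}
$$
has positive $\eta''$-measure, so $\dim_HB_y\ge s-1$ by \eqref{eq:frost}. By Lemma \ref{lem:sub}(ii), the map $z'+z''\mapsto z''$ is well defined and Lipschitz on $E'+E''$. It maps the fibre over $y$ onto $B_y$, and $E'+E''$ lies in a translate of $E$. So for every $\theta$ there is a Borel set $Y_\theta\subset\pi_\theta E$ with $\LL(Y_\theta)\ge c$, over which the fibres of $E$ have dimension at least $s-1$. This proves the first assertion.

We pass to almost every point by a density argument, as in \cite{Ra20,JS26b}. If $S_w$ has linear part $r_we^{2\pi\ii\alpha_w}$, then $\pi_\theta S_w(z)=\pi_\theta S_w(0)+r_w\pi_{\theta-\alpha_w}z$. Hence the fibres of $E$ over the Borel set
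$$
 Y=\bigcup_w\bigl(\pi_\theta S_w(0)+r_wY_{\theta-\alpha_w}\bigr)
$$
have dimension at least $s-1$. Every $y\in\pi_\theta E$ lies in $\pi_\theta S_w(E)$ for arbitrarily long words $w$. This set has diameter at most $Cr_w$ and meets $Y$ in measure at least $cr_w$. So $\pi_\theta E\setminus Y$ has no density point and is null. Letting $s\uparrow\dim_HE$ along a sequence proves the lower bound for the fibres. The upper bound holds for almost every $y$ by \cite[Theorem 7.7]{Ma95}.
\end{proof}

\appendix

\section{Diophantine criteria and examples}\label{sec:ex}

\subsection{Checking polynomial independence}

\begin{proof}[Proof of Corollary \ref{cor:cases}]
We verify (PI). In case (ii) it follows from Liouville's inequality, and in case (iii) from Baker's theorem on linear forms in logarithms \cite[Theorem 3.1]{Ba75}.

In case (i), let $\sigma$ be a large even integer, and suppose that for some $M\ge2$ every pair violates \eqref{eq:PI}. If some angle $\alpha_i$ has $\|a\alpha_i\|\ge M^{-\sigma}$ for all $1\le a\le M$, put $\alpha_*=\alpha_i$. Otherwise put $\alpha_*=0$. In both cases, for each $j$ there are $|a_j|\le M$ and $1\le b_j\le M$ with $\|a_j\alpha_*+b_j\alpha_j\|<M^{-\sigma}$. By Dirichlet's theorem, some $1\le q\le M^{\sigma/2}$ has $\|q\alpha_*\|\le M^{-\sigma/2}$. Then $q'=qb_1\cdots b_m\le M^{m+\sigma/2}$ satisfies $\|q'\alpha_j\|\le2M^{m-\sigma/2}$ for all $j$. By $(D)_\tau$,
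$$
 M^{(1-\tau)\sigma/2-(1+\tau)m}\le2/c.
$$
Since $\tau<1$ and $M\ge2$, this is false for large $\sigma$.
\end{proof}

\subsection{One rotation is not enough}

The following example uses the resonance mechanism of \cite{NPS12,Ra17}. We include it to show that the second angle is needed.

\begin{proposition}\label{prop:example}
For every $s<2$ there is a strongly separated IFS whose maps have the same linear part, whose angle satisfies $(D)_\tau$ for some $\tau$, and whose attractor satisfies $\dim_HE>s$ and $\LL(\pi_\theta E)=0$ for a dense $G_\delta$ set of $\theta$.
\end{proposition}

\begin{proof}
Let $N\ge5$ be an integer and $b=N+\ii$. Take the maps $z\mapsto(z+d)/b$ with $d\in\Z[\ii]$ and $|d|\le N/10$. They send the closed disc $B(0,1/8)$ to disjoint subdiscs, and $\dim_HE\to2$ as $N\to\infty$. The only roots of unity in $\Q(\ii)$ are $\pm1,\pm\ii$, so $b/\bar b$ is not one. Hence the angle is irrational, and by Baker's theorem it satisfies $(D)_\tau$ for some $\tau$.

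We have $b^nE\subset\Z[\ii]+B(0,1/8)$. If $\bigl|e^{-2\pi\ii\theta}-b^n/|b|^n\bigr|<|b|^{-n}$, it follows that
$$
 \pi_\theta E\subset|b|^{-n}\bigl(\Z+[-1/4,1/4]\bigr).
$$
For a dense $G_\delta$ set of $\theta$, this holds for infinitely many $n$. For such $\theta$, the set $\pi_\theta E$ has no density point.
\end{proof}

\end{document}
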